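\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Quantum periods of terminal Fano varieties]
{On quantum periods of terminal Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Mb}{\overline{M}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the quantum period of a Fano variety with arbitrary
terminal singularities, defined by means of the rational curves in its
smooth locus, satisfies a linear differential equation with polynomial
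coefficients. The regularized quantum period has integer coefficients
and satisfies a Fuchsian equation with rational exponents.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The mirror-symmetric approach to the classification of Fano varieties
(see \cite{ccggk}) is built on the {\em quantum period} and its
{\em regularization}:
$$
G_X(t)=\sum_{d\geq 0}p_d\,t^d,\qquad
\widehat G_X(t)=\sum_{d\geq 0}d!\,p_d\,t^d.
$$
For a smooth Fano variety $X$, one puts $p_0=1$ and $p_1=0$, and $p_d$
is the genus zero Gromov--Witten invariant
$\langle\tau_{d-2}(\pt)\rangle$ in anticanonical degree $d$. Both series
satisfy linear differential equations with polynomial coefficients, and
the equation of $\widehat G_X$ is expected to be a Picard--Fuchs
equation.

The Fano varieties produced by the minimal model program have terminal
singularities, and the classification is meant to include them (see
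\cite{ckpt}). However, the differential equations are derived from
quantum cohomology. Thus they are available when $X$ is smooth, has only
quotient singularities (see \cite{agv}), or deforms to such a variety.
To our knowledge, their existence for a general terminal Fano variety
has been open.

For smooth Fano varieties, enumerative interpretations of $p_d$ are due
to Tonkonog \cite{ton} and, under additional hypotheses, to Mandel
\cite{man}. The singularities of the quantum differential equation were
studied by Pomerleano and Seidel \cite{ps}. In the singular case, He,
Sheshmani, and Yau \cite{hsy} recently defined descendant invariants of
threefolds on suitable resolutions, and studied quantum periods under
flips. Xu \cite{xu} and Chen and Tseng \cite{ct} proved that the smooth
locus of a klt Fano variety contains free rational curves.

In this paper, $p_d$ is defined for every terminal Fano variety by using
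only the rational curves in the smooth locus (Definition \ref{period}).
The resulting series is constant in families, and it is the usual
quantum period when $X$ is smooth or has quotient singularities
(Proposition \ref{compat}). Our aim is the following theorem, which
holds in every dimension and does not require $\mathbb Q$-factoriality.

\vspace{3mm}

All varieties are defined over $\mathbb C$.

\begin{thm}[Differential equations for terminal Fano varieties]\label{main}
Let $X$ be a Fano variety with terminal singularities. Let
$Y\longrightarrow X$ be a resolution as in {\em \ref{resol}} below, and
put $b=\dim H^{\mathrm{even}}(Y,\mathbb Q)$.
\begin{itemize}
\item[(1)] There are $P_0,\dots,P_b\in\mathbb Q[t]$, not all zero, such
that
$$
\sum_{j=0}^{b}P_j(t)\Bigl(t\frac{d}{dt}\Bigr)^{j}G_X(t)=0.
$$
\item[(2)] Every $d!\,p_d$ is a non-negative integer, and there is a
constant $c$ such that $d!\,p_d\leq c^{\,d}$ for all $d$.
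\item[(3)] $\widehat G_X$ satisfies a Fuchsian differential equation
whose exponents are all rational. Moreover, $G_X$ satisfies an equation
which is singular only at $0$ and $\infty$, and is regular singular with
rational exponents at $0$.
\item[(4)] The growth rate $\limsup_d\,(d!\,p_d)^{1/d}$ is an algebraic
number, and it is at least $1$.
\end{itemize}
\end{thm}

The main assertion is (1). We do not construct a quantum cohomology ring
for $X$. Instead, we use the positivity of the discrepancies to find an
effective exceptional divisor $N$ on $Y$ such that $N-K_Y$ is ample.
When curve classes are graded by their degree against $N$, the series
$G_X$ turns out to be the lowest part of a Gromov--Witten series of $Y$.
The lowest part of the quantum differential equation of $Y$ then has only
finitely many terms, and it annihilates $G_X$.

For (3) and (4), we use two known theorems. The first one combines
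results of D.~and G.~Chudnovsky, Katz, and Andr\'e; see \cite[\S 3 and
Theorems 4.2, 4.3]{andre}.

\begin{thm}[$G$-functions and $E$-functions]\label{andre}
Let $(c_d)_{d\geq 0}$ be a sequence of integers of at most exponential
growth. Assume that $\sum c_dt^d$ is annihilated by a non-zero linear
differential operator over $\mathbb Q(t)$. Then such an operator of
minimal order has only regular singular points on $\mathbb P^1$, and its
exponents are rational. Furthermore, $\sum c_dt^d/d!$ is annihilated by
a non-zero operator over $\overline{\mathbb Q}(t)$ which is singular
only at $0$ and $\infty$, and is regular singular with rational
exponents at $0$.
\end{thm}

The second one is \cite[Theorem 1.1]{xu}. It enters only in the lower
bound in (4).

\begin{thm}[Free curves on klt Fano varieties]\label{free}
The smooth locus of a klt Fano variety contains a free rational curve.
\end{thm}

\begin{notation}
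A {\em Fano variety} is a normal projective variety $X$ of positive
dimension such that $-K_X$ is $\mathbb Q$-Cartier and ample. Its smooth
locus is denoted by $X^\circ$. A non-constant morphism $g$ from
$\mathbb P^1$ to a smooth variety is {\em free} if the pull-back of the
tangent bundle is globally generated. We write $\mu_k\subset\mathbb G_m$
for the group of $k$-th roots of unity. Cycles have rational
coefficients.
\end{notation}

\section{Preliminaries}\label{sec2}

This section fixes the set-up and contains the definition of the quantum
period. From now on, $X$ is a terminal Fano variety.

\begin{say}\label{resol}
Let $\rho:Y\longrightarrow X$ be a resolution obtained by a sequence of
blow-ups with centers over $\Sing X$. There is an effective divisor
$\sum e_iF_i$ with support $\rho^{-1}(\Sing X)$ whose negative is
$\rho$-ample. Since $X$ is terminal, we have
$$
K_Y=\rho^*K_X+\sum a_iF_i\quad\text{with every } a_i>0.
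$$
We fix a small rational number $\varepsilon>0$ and put
$$
A:=-\rho^*K_X-\varepsilon\sum e_iF_i,\qquad
N:=K_Y+A=\sum(a_i-\varepsilon e_i)F_i.
$$
Then $A$ is ample, and every $F_i$ has positive coefficient in $N$.
\end{say}

\begin{say}\label{good}
We treat $X$ and $Y$ at the same time. So let $V$ be either $X$ or $Y$.

By \cite[II.3.11]{kollar}, there are countably many proper closed subsets
of $Y$ whose union contains every non-free rational curve. We call them
the {\em bad subsets} of $Y$. The bad subsets of $X$ are their images,
together with $\Sing X$. A point of $V$ is {\em good} if it lies in no
bad subset. We fix a good point $p\in X$, and regard it also as a good
point of $Y$.

Let $g:\mathbb P^1\longrightarrow V$ be a morphism whose image contains a
good point. It lifts uniquely to
$\widetilde g:\mathbb P^1\longrightarrow Y$, and we put
$$
\delta(g):=\deg\widetilde g^{\,*}(-K_Y).
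$$
If $g$ is not constant, then $\widetilde g$ is free. In this case,
$\delta(g)\geq2$, and $\widetilde g$ has non-negative degree against
every effective divisor. The scheme of morphisms
$\mathbb P^1\longrightarrow Y$ sending $\infty$ to $p$ is smooth, and it
has dimension $\delta(g)$ at $\widetilde g$ (see
\cite[II.1.7]{kollar}).
\end{say}

\begin{say}
A {\em based map} to $V$ is a non-constant genus zero stable map
$f:(C,\infty)\longrightarrow V$ with one marked point $\infty$, such that
$f(\infty)=p$. Based maps of a fixed degree against an ample divisor form
a proper Deligne--Mumford stack. Let $\mathcal L$ be the line bundle on
it with fiber $T^*_\infty C$, and put $\psi=c_1(\mathcal L)$.

For an integer $d\geq 2$, let $\Mb_d$ be the stack of based maps to $X$
of degree $d$ against $-K_X$. Let $M_d\subset\Mb_d$ be the open substack
on which $C$ is smooth and $f(C)\subset X^\circ$. By \ref{good}, $M_d$ is
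empty or smooth of pure dimension $d-2$. It need not be dense in $\Mb_d$.
\end{say}

\begin{defn}[Quantum period]\label{period}
Let $Z_d$ be the closure of $M_d$ in $\Mb_d$. We put $p_0=1$, $p_1=0$,
and
$$
p_d:=\int_{Z_d}\psi^{d-2}\qquad(d\geq 2).
$$
We define $G_X=\sum p_dt^d$ and $\widehat G_X=\sum d!\,p_dt^d$.
Proposition \ref{lowest} will show that these series are independent of
the good point $p$.
\end{defn}

\begin{say}\label{gw}
We need the following facts from the Gromov--Witten theory of $Y$ (see
\cite[Chapter 10]{ck}). Let $\Lambda$ be the ring of formal sums
$\sum c_\beta Q^\beta$ with $c_\beta\in\mathbb Q$, where $\beta$ runs
through the numerical classes of effective integral $1$-cycles on $Y$.
Only finitely many such classes have $A\cdot\beta$ below a given bound,
and $\Lambda$ is an integral domain. We put
$H:=H^{\mathrm{even}}(Y,\mathbb Q)$, and denote the small quantum product
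on $H\otimes\Lambda$ by $*$. This product is homogeneous if $H^{2i}$ has
degree $i$ and $Q^\beta$ has degree
$$
d(\beta):=-K_Y\cdot\beta.
$$
Let $\theta$ be the derivation with $\theta Q^\beta=d(\beta)Q^\beta$. We
put
$$
G:=1+\sum_{d(\beta)\geq2}
\langle\tau_{d(\beta)-2}(\pt)\rangle_\beta\,Q^\beta\in\Lambda.
$$
\end{say}

The next lemma is one component of the quantum differential equation
(cf.~\cite{giv}). We include the proof to fix the normalization.

\begin{lem}\label{qde}
There is a $\Lambda$-linear map $S:H\otimes\Lambda\longrightarrow\Lambda$
such that $S(1)=G$ and
$\theta S(u)=S(\theta u+c_1(Y)*u)$ for every $u\in H\otimes\Lambda$.
\end{lem}

\begin{proof}
For $\alpha\in H$, we put
$$
S(\alpha):=\int_Y\alpha\cup\pt+
\sum_{\beta\neq0}\sum_{k\geq0}
\langle\alpha,\tau_k(\pt)\rangle_\beta\,Q^\beta.
$$
The sum over $k$ is finite for dimension reasons. The string equation
gives $S(1)=G$. Write $c_1=c_1(Y)$. As $c_1\cup\pt=0$, the divisor
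equation gives
$$
\theta S(\alpha)=\sum_{\beta\neq0}\sum_{k\geq0}
\langle c_1,\alpha,\tau_k(\pt)\rangle_\beta\,Q^\beta.
$$
The terms with $k=0$ add up to $\int_Y(c_1*\alpha)\cup\pt$. By the
topological recursion relation, the terms with a given $k\geq1$ add up to
$\sum_{\beta\neq 0}\langle c_1*\alpha,\tau_{k-1}(\pt)\rangle_\beta
Q^\beta$. Hence $\theta S(\alpha)=S(c_1*\alpha)$. The Leibniz rule gives
the general case.
\end{proof}

\begin{say}\label{cones}
Let $\mathbb G_m$ act linearly on an affine space $\mathbb A$ with
positive weights $w_1,\dots,w_M$. Let $W\subset\mathbb A$ be a reduced
invariant closed subscheme of pure dimension $d$, with Hilbert series
$h_W(u)$. We put
$$
\mult W:=\lim_{u\to1}(1-u)^dh_W(u)>0.
$$
If $d\geq 1$, this is the degree of $\mathcal O(1)$ on the stack
$[(W\setminus0)/\mathbb G_m]$.
\end{say}

\begin{lem}\label{hilb}
Let $W$ be as in {\em \ref{cones}}.
\begin{itemize}
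\item[(1)] If $\dim W^{\mu_k}\leq d/k$ for every $k\geq1$, then
$d!\mult W\in\mathbb Z$.
\item[(2)] Suppose that $W$ is a union of irreducible components of the
zero set of some homogeneous polynomials whose weights lie between $1$
and $w$. Then $\mult W\leq w^{M-d}/(w_1\cdots w_M)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The Hilbert series of a finitely generated graded module has poles
only at roots of unity, and their orders are at most the dimension of the
support. Fix $k$, and take the Koszul complex over $\mathcal O(W)$ of
those coordinates whose weights are not divisible by $k$. It expresses
$h_W(u)\prod_{k\nmid w_i}(1-u^{w_i})$ as an alternating sum of Hilbert
series of modules supported on $W^{\mu_k}$. So the pole of $h_W$ at a
primitive $k$-th root of unity has order at most $\lfloor d/k\rfloor$.
This is exactly the vanishing order of $\prod_{j=1}^d(1-u^j)$ at that
point. Therefore $h_W(u)\prod_{j=1}^d(1-u^j)$ is a polynomial. Its
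coefficients are integers, and its value at $u=1$ is $d!\mult W$.

(2) We start from the list consisting of $\mathbb A$. If one of the given
polynomials $g$ does not vanish on a member $Z$ of the list, we replace
$Z$ by the irreducible components of $Z\cap\{g=0\}$. Their multiplicities
add up to at most $w\mult Z$. So the sum of
$w^{\dim Z}\mult Z$ over the list does not increase. The process stops,
and the final list contains every irreducible component of the zero set.
Thus $w^d\mult W\leq w^M\mult\mathbb A=w^M/(w_1\cdots w_M)$.
\end{proof}

Here is a variety which is covered neither by the orbifold theory nor by
smoothing.

\begin{ex}[Cone over $\mathbb P^2\times\mathbb P^2$]\label{example}
Let $X\subset\mathbb P^9$ be the cone over the Segre variety
$\mathbb P^2\times\mathbb P^2\subset\mathbb P^8$. It is a terminal Fano
$5$-fold with $-K_X=\mathcal O_X(4)$. The vertex is not a quotient
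singularity, since it is not $\mathbb Q$-factorial, and it is rigid (see
\cite{sch}). A based map $\mathbb P^1\longrightarrow X^\circ$ is given by
seven polynomials of degrees at most $i,i,i,j,j,j$, and $i+j$, whose top
coefficients are prescribed. The space of such polynomials is finite and
birational over a component of the variety $W_{4(i+j)}$ of Lemma
\ref{multp} below. Hence
$$
G_X(t)=\sum_{i,j\geq0}\frac{t^{4(i+j)}}{(i!)^3\,(j!)^3\,(i+j)!}.
$$
\end{ex}

\section{Preparation}\label{sec3}

In this section, we bound the power of $\psi$ which can be non-zero on a
family of based maps, and we use this bound to compare $G_X$ with $G$. As
before, $V$ is either $X$ or $Y$.

\begin{say}\label{tails}
Let $f:(C,\infty)\longrightarrow V$ be a based map, and let $C_0$ be the
component of $C$ containing $\infty$. The connected components of the
closure of $C\setminus C_0$ are called the {\em tails}. By stability, $f$
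is non-constant on every tail. A tail is {\em good} if its attaching
point maps to a good point. A component $R$ of $C$ is {\em good} if $f|_R$
is non-constant and $f(R)$ contains a good point. We define
$$
\nu(f):=\delta(f|_{C_0})+\#\{\text{good tails}\},\qquad
\delta(f):=\sum_{R\text{ good}}\delta(f|_R).
$$
A good tail contains a good component, and each good component
contributes at least $2$ to $\delta(f)$. Therefore
\begin{equation}\label{nu}
\nu(f)\leq\delta(f),
\end{equation}
and equality holds only if no tail contains a good component.
\end{say}

\begin{say}\label{quasi}
We use a based version of Givental's contraction from stable maps to
quasi-maps (see \cite{giv}). Embed $V$ in $\mathbb P^m$ so that
$p=(1:0:\dots:0)$. Let $\mathbb A_e$ be the affine space of tuples
$x=(x_0,\dots,x_m)$ of polynomials in $z$, where $x_0$ is monic of degree
$e$ and $\deg x_i<e$ for $i>0$. We give weight $k$ to the coefficients of
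$z^{e-k}$. The origin of $\mathbb A_e$ is $(z^e,0,\dots,0)$. Let
$\mathbb A'_e\subset\mathbb A_e$ be the hyperplane on which the roots of
$x_0$ add up to zero. Translation of $z$ gives an equivariant isomorphism
$\mathbb A_e\simeq\mathbb A'_e\times\mathbb A^1$, where $\mathbb A^1$ has
weight one.

Let $f$ be a based map of degree $e$ in $\mathbb P^m$, and choose an
affine coordinate $z$ on $C_0\setminus\{\infty\}$. Write
$f|_{C_0}=(f_0:\dots:f_m)$, where the $f_i$ are polynomials without a
common zero and $f_0$ is monic. Suppose that the $j$-th tail has degree
$m_j$ and is attached at $z=z_j$. We call
$$
x=(f_0,\dots,f_m)\cdot\prod_j(z-z_j)^{m_j}\in\mathbb A_e
$$
a {\em quasi-map of $f$}.
\end{say}

\begin{lem}\label{phi}
Let $\Mb$ be the reduced stack of based maps to $V$ of degree $e$. Taking
quasi-maps defines a morphism
$$
\Phi:\Mb\longrightarrow[(\mathbb A'_e\setminus0)/\mathbb G_m]
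$$
with $\Phi^*\mathcal O(1)=\mathcal L$.
\end{lem}

\begin{proof}
Let $\pi:\mathcal C\longrightarrow B$ be a family of based maps over a
reduced scheme, with marked section $\sigma$. Locally on $B$, choose $z$
such that $1,z$ is a basis of $\pi_*\mathcal O(\sigma)$. On each fiber,
$z$ is an affine coordinate on $C_0\setminus\{\infty\}$ and is constant
on the tails.

Fix a point of $B$, and let $\ell$ be a general linear form with
$\ell(1,0,\dots,0)=1$. Near the fixed point, the subscheme
$D\subset\mathcal C$ cut out by $\ell$ is finite and flat of degree $e$
over $B$, and it misses $\sigma$. The characteristic polynomial of $z$
acting on $\pi_*\mathcal O_D$ has regular coefficients, and at each point
it equals $\ell(x)$. Since such forms $\ell$ span the space of linear
forms, all the coefficients of $x$ are regular functions on $B$.

After a translation of $z$, we have $x\in\mathbb A'_e$. Then $z$ is
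unique up to a unit. If $c$ is a coefficient of weight $k$, then
$c\cdot d(1/z)^{\otimes k}$ does not depend on this unit, so it is a
section of $\mathcal L^{\otimes k}$. At a common zero of these sections,
$f|_{C_0}$ would be constant and there would be only one tail. This
contradicts stability.
\end{proof}

\begin{lem}\label{dim}
Let $k$ and $l$ be positive integers. Consider the $\mu_k$-fixed points
of $\mathbb A_e$ which are quasi-maps of based maps $f$ with
$\nu(f)\leq l$. They lie in a countable union of constructible sets of
dimension at most $l/k$.
\end{lem}

\begin{proof}
Let $x$ be such a point. It is determined by $f|_{C_0}$ and the divisor
$\sum m_j[z_j]$, and both are invariant under $\mu_k$. So
$f|_{C_0}(z)=g(z^k)$ for a morphism $g:\mathbb P^1\longrightarrow V$ with
$g(\infty)=p$. By \ref{good}, the lift $\widetilde g$ belongs to one of
countably many varieties $T$, and
$\dim T=\delta(g)=\delta(f|_{C_0})/k$.

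Let $B$ be a bad subset. Since $p\notin B$, the closed set
$$
\{(g,z)\in T\times\mathbb A^1\mid g(z^k)\in B\}
$$
is quasi-finite over $T$. So the attaching points of the tails which are
not good add no parameter. Neither does an attaching point at $z=0$. The
remaining attaching points belong to good tails. They form free
$\mu_k$-orbits, and each orbit adds one parameter. The numbers $m_j$ and
the bad subsets involved give only countably many possibilities. Hence
the number of parameters is at most $\nu(f)/k$.
\end{proof}

\begin{prop}\label{vanish}
Let $d\geq2$, and let $Z\subset\Mb$ be a closed substack on which
$\nu\leq d-1$. Then $\int_\alpha\psi^{d-2}=0$ for every $(d-2)$-cycle
$\alpha$ on $Z$.
\end{prop}

\begin{proof}
We may assume that $Z$ is not empty. The quasi-maps of the members of
$Z$, for all choices of $z$, form a constructible subset of $\mathbb A_e$
of dimension $\dim\Phi(Z)+2$. Since $\mathbb C$ is uncountable, Lemma
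\ref{dim} with $k=1$ gives $\dim\Phi(Z)\leq d-3$. Now we apply Lemma
\ref{phi} and the projection formula.
\end{proof}

We first apply this to $X$.

\begin{lem}\label{forced}
We have $\nu\leq d$ on $\Mb_d$, and $\nu\leq d-1$ on
$\Mb_d\setminus M_d$. Consequently, if $\alpha$ is a $(d-2)$-cycle class
on $\Mb_d$ whose restriction to $M_d$ is the fundamental class, then
$\int_\alpha\psi^{d-2}=p_d$.
\end{lem}

\begin{proof}
Let $R$ be a good component, and $\widetilde R$ its lift to $Y$. Then
$$
-K_X\cdot R=\delta(f|_R)+\sum a_i\,F_i\cdot\widetilde R\geq\delta(f|_R).
$$
Since $a_i>0$, equality holds only if $f(R)\subset X^\circ$. Every other
non-constant component has positive degree against $-K_X$. Together with
\eqref{nu}, this gives $\nu(f)\leq\delta(f)\leq d$.

If $\nu(f)=d$, then every non-constant component is good and maps into
$X^\circ$, and no tail contains such a component. So there are no tails,
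and $f\in M_d$. Finally, $\alpha-[Z_d]$ is represented by a cycle on
$\Mb_d\setminus M_d$, to which Proposition \ref{vanish} applies.
\end{proof}

\begin{prop}\label{compat}
The quantum period has the following properties.
\begin{itemize}
\item[(1)] If $X$ has only quotient singularities, for example if $X$ is
smooth, then $p_d$ is the Gromov--Witten invariant
$\langle\tau_{d-2}(\pt)\rangle$ in degree $d$ of the canonical smooth
Deligne--Mumford stack over $X$.
\item[(2)] Let $\mathcal X\longrightarrow T$ be a flat projective
morphism onto a smooth connected curve. Assume that $K_{\mathcal X}$ is
$\mathbb Q$-Cartier and that all the fibers are terminal Fano varieties.
Then all the fibers have the same quantum period.
\end{itemize}
\end{prop}

\begin{proof}
(1) We restrict the virtual class of \cite{agv} to the fiber of the
evaluation map over $p$, and push it forward to $\Mb_d$. Over $M_d$, the
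moduli stacks agree, the maps are unobstructed, and the evaluation map is
smooth. So the resulting class satisfies the hypothesis of Lemma
\ref{forced}.

(2) Take two distinct fibers and a good point in each, and join the two
points by an irreducible curve. After base change to its normalization,
there is a section through both points. Consider the stack of maps of
degree $d$ to the fibers which are based at this section. It is proper
over $T$. The free maps from $\mathbb P^1$ to the smooth loci of the
fibers form an open substack, which is smooth over $T$ of relative
dimension $d-2$. Its closure is flat and proper over $T$, so $\psi^{d-2}$
has the same degree on all the fibers of the closure. At the two chosen
points, this degree is $p_d$ by Lemma \ref{forced}.
\end{proof}

The key point of the paper is the following comparison on $Y$. Note that
$-K_Y$ need not be nef, so that in general the coefficients of $G$ do not
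count irreducible curves.

\begin{prop}\label{lowest}
Every monomial $Q^\beta$ which occurs in $G$ satisfies
$N\cdot\beta\geq0$. Let $G_0$ be the sum of the terms of $G$ with
$N\cdot\beta=0$. Then the substitution $Q^\beta\mapsto t^{d(\beta)}$
sends $G_0$ to $G_X(t)$.
\end{prop}

\begin{proof}
Let $\beta$ be a class with $d:=d(\beta)\geq2$ and $N\cdot\beta\leq0$.
Let $\Mb_\beta$ be the stack of based maps to $Y$ of class $\beta$, and
$M_\beta$ the open substack on which the domain is smooth.

Take $f\in\Mb_\beta$. We write $\beta=\beta'+\beta''$, where $\beta'$ is
the sum of the classes of the good components. These components are free,
so $N\cdot\beta'\geq0$, and hence $N\cdot\beta''\leq0$. Since
$-K_Y=A-N$, we obtain
$$
d=\delta(f)+A\cdot\beta''-N\cdot\beta''
\geq\nu(f)+A\cdot\beta''\geq\nu(f).
$$
If $\nu(f)=d$, then $\beta''=0$ because $A$ is ample, and equality holds
in \eqref{nu}. So $f$ has no tails. Thus $\nu\leq d-1$ on
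$\Mb_\beta\setminus M_\beta$.

The coefficient of $Q^\beta$ in $G$ is the integral of $\psi^{d-2}$ over
the Gysin restriction of the virtual class to $\Mb_\beta$. This is a
$(d-2)$-cycle class. It restricts to the fundamental class on $M_\beta$,
since the maps in $M_\beta$ are free. By Proposition \ref{vanish}, the
coefficient is the integral of $\psi^{d-2}$ over the closure of
$M_\beta$.

If $N\cdot\beta<0$, then no free curve has class $\beta$, and the
coefficient is zero. If $N\cdot\beta=0$, then the curves in $M_\beta$
miss every $F_i$. Conversely, a curve in $X^\circ$ lifts to a curve of
degree zero against $N$. So $M_d$ is the disjoint union of the $M_\beta$
with $N\cdot\beta=0$ and $d(\beta)=d$. These classes satisfy
$A\cdot\beta=d$, so there are finitely many of them.

Finally, composition with $\rho$ and stabilization give a morphism
$\Mb_\beta\longrightarrow\Mb_d$. It does not contract $C_0$. Indeed,
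$\rho$ is an isomorphism near $p$, so a non-constant component or tail
through $p$ remains non-constant in $X$. Hence this morphism is
compatible with $\psi$, and the integrals over the closures of the
$M_\beta$ add up to $p_d$.
\end{proof}

For the integrality, we describe $p_d$ as a multiplicity.

\begin{lem}\label{multp}
Embed $X$ in $\mathbb P^m$ as in {\em \ref{quasi}}, with
$\mathcal O_X(1)\equiv-rK_X$ for some $r>0$. Assume that $M_d$ is not
empty, and put $e=rd$. Let $U_d\subset\mathbb A_e$ be the set of tuples
without a common zero which define a morphism
$\mathbb P^1\longrightarrow X^\circ$, and let $W_d$ be its closure. Then
$W_d$ has pure dimension $d$, and
$$
p_d=\mult W_d,\qquad\dim W_d^{\mu_k}\leq d/k\quad\text{for every }k\geq1.
$$
\end{lem}

\begin{proof}
The locally closed set $U_d$ is the space of morphisms
$\mathbb P^1\longrightarrow X^\circ$ of anticanonical degree $d$ sending
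$\infty$ to $p$. It has pure dimension $d$ by \ref{good}. It is invariant
under translation, so $W_d\simeq W'_d\times\mathbb A^1$ with
$W'_d=W_d\cap\mathbb A'_e$. The morphism $\Phi$ identifies $M_d$ with
$[(U_d\cap\mathbb A'_e)/\mathbb G_m]$. Since $Z_d$ is proper, $\Phi$ maps
it birationally onto $[(W'_d\setminus0)/\mathbb G_m]$. Therefore
$p_d=\mult W'_d=\mult W_d$.

It also follows that a point of $W_d$ is either a translate of the origin
or a quasi-map of a member of $\Mb_d$. For $k\geq2$, the only
$\mu_k$-fixed translate of the origin is the origin itself. So the last
assertion follows from Lemmas \ref{dim} and \ref{forced}.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

\begin{proof}[Proof of {\em Theorem \ref{main}}]
We prove (1) in the first three steps, and the other assertions in the
last two.

\begin{step}
Let $\Lambda'\subset\Lambda$ be the subring of those series in which
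$d(\beta)$ takes only finitely many values. We put
$$
u_0:=1,\qquad u_{j+1}:=\theta u_j+c_1(Y)*u_j.
$$
The operator $\theta$ has degree zero and $c_1(Y)*$ has degree one. So
$u_j$ is a sum of homogeneous elements of degrees $0,\dots,j$. In
particular, $u_j\in H\otimes\Lambda'$.

This module is free of rank $b$ over the integral domain $\Lambda'$.
Hence there are $\lambda_0,\dots,\lambda_b\in\Lambda'$, not all zero,
with $\sum\lambda_ju_j=0$. By Lemma \ref{qde}, we have
$S(u_j)=\theta^jG$. Therefore
\begin{equation}\label{eqY}
\sum_{j=0}^b\lambda_j\,\theta^jG=0.
\end{equation}
\end{step}

\begin{step}
The $\lambda_j$ are in general infinite series. Let $\Sigma$ be the set
of classes which occur in at least one of them. On $\Sigma$, the function
$d(\beta)$ is bounded, and
$$
N\cdot\beta=A\cdot\beta-d(\beta).
$$
Since $A$ is ample, only finitely many $\beta\in\Sigma$ have
$N\cdot\beta$ below a given bound. So $N\cdot\beta$ has a minimum $n_0$
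on $\Sigma$, and it is attained on a finite set $\Sigma_0$.

Let $\overline\lambda_j$ be the sum of the terms of $\lambda_j$ with
$\beta\in\Sigma_0$. These are finite sums, and they are not all zero. We
collect the terms of \eqref{eqY} with $N\cdot\beta=n_0$. By Proposition
\ref{lowest}, we obtain
\begin{equation}\label{eqX}
\sum_{j=0}^b\overline\lambda_j\,\theta^jG_0=0.
\end{equation}
\end{step}

\begin{step}
The substitution $Q^\beta\mapsto t^{d(\beta)}$ might kill every
$\overline\lambda_j$, so we introduce an auxiliary variable $s$. Choose a
divisor $L$ on $Y$ such that the integers $L\cdot\beta$ for
$\beta\in\Sigma_0$ are distinct. We substitute
$$
Q^\beta\longmapsto s^{L\cdot\beta}\,t^{d(\beta)}
$$
in \eqref{eqX}. This is legitimate, because only finitely many effective
classes have given values of $N\cdot\beta$ and $d(\beta)$. We get an
identity
$$
\sum_{j=0}^bR_j(s,t)\Bigl(t\frac{\partial}{\partial t}\Bigr)^jG_0(s,t)=0
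$$
in the integral domain $\mathbb Q[s^{\pm1}]((t))$. Here the
$R_j\in\mathbb Q[s^{\pm1},t^{\pm1}]$ are not all zero, and
$G_0(1,t)=G_X(t)$ by Proposition \ref{lowest}.

We divide the identity by the largest power of $s-1$ which divides every
$R_j$, put $s=1$, and multiply by a power of $t$. The result is a
non-trivial equation as in (1).
\end{step}

\begin{step}
We prove (2). We may assume that $d\geq2$ and that $M_d$ is not empty.
Embed $X$ in $\mathbb P^m$ by $|-rK_X|$ for a suitable positive integer
$r$, and put $e=rd$. By Lemmas \ref{multp} and \ref{hilb} (1), $d!\,p_d$
is a positive integer.

Let $X$ be cut out by forms $\varphi$ of degree at most $h$. The
non-zero coefficients of the polynomials $\varphi(x(z))$ are homogeneous
functions on $\mathbb A_e$ whose weights lie between $1$ and $he$. The
set $U_d$ is open in their common zero set, so $W_d$ is a union of
irreducible components of this zero set. Lemma \ref{hilb} (2) gives
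$$
p_d\leq\frac{(he)^{(m+1)e-d}}{(e!)^{m+1}}.
$$
Since $d!\leq(he)^d$ and $e!\geq(e/3)^e$, we conclude that
$d!\,p_d\leq(3h)^{(m+1)rd}$.
\end{step}

\begin{step}
By (1), the sequence $(p_d)$ satisfies a non-trivial linear recurrence
with coefficients in $\mathbb Q[d]$. Then so does $(d!\,p_d)$. Hence
$\widehat G_X$ is annihilated by a non-zero operator with coefficients in
$\mathbb Q[t]$. In view of (2), Theorem \ref{andre} now gives (3).

By Theorem \ref{free}, $X^\circ$ contains a free rational curve, say of
anticanonical degree $d_0$. Its deformations cover a dense open subset of
$X$. As $G_X$ is independent of $p$, we may assume that one of them
passes through $p$. Taking covers, we see that $M_{kd_0}$ is not empty
for any $k\geq1$. So $(kd_0)!\,p_{kd_0}\geq1$ by Step 4. Thus the radius
of convergence of $\widehat G_X$ is positive and at most $1$.

The coefficients of $\widehat G_X$ are non-negative, so this radius is a
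singular point of $\widehat G_X$ by Pringsheim's theorem. Therefore it is
a root of the leading coefficient of the above operator. This proves (4).
\end{step}

The proof of Theorem \ref{main} is finished.
\end{proof}

\begin{rem}[Limits of the method]\label{limits}
Proposition \ref{lowest} needs the discrepancies to be strictly positive.
Let $X=\mathbb P(1,1,2)$, which is canonical, and let $Y=\mathbb F_2$.
Counting curves in $X^\circ$ as in Example \ref{example} gives $p_4=1/2$.
On the other hand, the class $\beta$ with $d(\beta)=4$ which is
orthogonal to the $(-2)$-curve deforms to the class $(1,1)$ on
$\mathbb P^1\times\mathbb P^1$, so
$\langle\tau_2(\pt)\rangle_\beta=1$. We do not know whether Theorem
\ref{main} (1) holds for all klt Fano varieties. Also, Theorem \ref{main}
(3) shows that the equation of $\widehat G_X$ has regular singularities
and quasi-unipotent local monodromies, as a Picard--Fuchs equation does,
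but we do not prove that it comes from a family of varieties.
\end{rem}

\end{document}
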